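\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{lemma}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{lemA}{Lemma A}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{Remarkapp}{Remark}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cV}{{\mathcal V}}
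\newcommand{\iter}[1]{^{\langle #1\rangle}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title[Decompositions of iterates]{On decompositions of iterates in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zieve and M\"uller proved that all decompositions of all iterates of a complex polynomial come from one iterate of bounded order, unless the polynomial is conjugate to a power or, up to sign, a Chebychev polynomial. We extend this to polarized endomorphisms $f$ of normal projective varieties of any dimension. If $f$ is not a self-covering of an orbifold, then the decompositions of its iterates come from a single iterate if and only if no iterate of $f$ preserves a fibration. On $\PP^k$, the order of the required iterate is bounded in terms of $k$ and $\deg(f)$. This was previously known for polynomials, for tame rational functions, and for a general endomorphism of $\PP^k$. We also show that the number of irreducible components of $f\iter{n}(x)=f\iter{n}(y)$ grows linearly precisely when no iterate of $f$ preserves a fibration on a finite cover. Finally, two endomorphisms $f,\tilde f$ of $\PP^k$ of this kind have a common iterate if and only if the varieties $f\iter{m}(x)=\tilde f\iter{n}(y)$ have unboundedly many components.
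\end{abstract}


\maketitle


\section{Introduction}

In 1922, Ritt \cite{Ritt} described the different ways of writing a complex polynomial as a composition. Questions in dynamics call for more than this, namely control of the decompositions of all the iterates $f\iter{n}$ of a map $f$ at once. For polynomials, such control was obtained by Zieve and M\"uller \cite[Thm.~1.4]{ZM}: if $f$ has degree $q>1$ and is not conjugate to $z^q$ or $\pm T_q$, then every decomposition of $f\iter{n}$ is obtained from a decomposition of some $f\iter{m}$ with $m\le\log_2(q+2)$ by attaching copies of $f$ at the two ends. This was a main ingredient in the theorem of Ghioca, Tucker and Zieve on intersections of orbits \cite{GTZ}.

The proof rests on Ritt's theorems, which are false already for rational functions. Using genus estimates instead, Pakovich \cite{Ptame} obtained a bound on $m$ for rational functions which are \emph{tame}, meaning that the diagonal is the only component of $f(x)=f(y)$ of genus at most one. He predicted that the only rational functions without such a bound are among the power, Chebychev and Latt\`es maps. In higher dimension, Zhang \cite{Zhang} recently determined the decompositions of iterates of a general endomorphism of $\PP^k$. He assumes, among other things, that the ramification divisor is reduced and irreducible, maps birationally onto its image, and has infinite orbit. This excludes all polynomial endomorphisms, all postcritically finite maps, and all compositions of two maps of degree greater than one.

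In this paper we treat the problem in every dimension, with no genericity assumption. Throughout, $X$ is a normal complex projective variety of dimension $k\ge 1$. An endomorphism $f$ of $X$ is \emph{polarized} if $f^*A$ is numerically equivalent to $qA$ for some ample divisor $A$ and some integer $q>1$. Such an $f$ is finite of degree $q^k$. Every endomorphism of $\PP^k$ given by forms of degree $q>1$ is polarized. For a prime divisor $D$ on $X$, we write $e_f(D)$ for the ramification index of $f$ along $D$.

\begin{defi}
We say $f$ is \emph{parabolic} if there is a function $\nu$ from the prime divisors of $X$ to $\{1,2,\dots,\infty\}$, equal to $1$ with finitely many exceptions, such that $\nu(f(D))=e_f(D)\nu(D)$ for every $D$.
\end{defi}

In other words, $f$ is a self-covering of an orbifold, at least in codimension one. The parabolic maps of $\PP^1$ are exactly the Latt\`es maps and the conjugates of $z^{\pm q}$ and $\pm T_q$ \cite{Milnor}. In higher dimension the typical examples again come from tori and abelian varieties; see \cite{DS,MYY}. But now there is a second source of decompositions: an iterate of a product map can be split at different places in the two coordinates.

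\begin{defi}
We say $f$ is \emph{fibred} if $\pi\circ f=u\circ\pi$ for some dominant rational maps $\pi\colon X\dashrightarrow B$ and $u\colon B\dashrightarrow B$ with $0<\dim B<k$. We say $f$ is \emph{virtually fibred} if some iterate of $f$ lifts to a fibred endomorphism of a normal variety which is finite over $X$ and of the same dimension.
\end{defi}

A \emph{decomposition} of $f\iter{n}$ is an expression $f\iter{n}=a\circ b$, where $b\colon X\dashrightarrow Y$ and $a\colon Y\dashrightarrow X$ are dominant rational maps and $Y$ is any variety. Our main result says that fibrations are the only new obstruction.

\begin{thm}\label{main}
Let $f$ be a polarized endomorphism of $X$ which is not parabolic. The following are equivalent:
\begin{enumerate}
\item[(\thethm.1)] No iterate of $f$ is fibred.
\item[(\thethm.2)] There is an integer $N$ such that every decomposition $a\circ b$ of every iterate of $f$ satisfies
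\[
a=f\iter{i}\circ\hat a\quad\text{ and }\quad b=\hat b\circ f\iter{j}\quad\text{ and }\quad \hat a\circ\hat b=f\iter{m}
\]
for some rational maps $\hat a,\hat b$ and some $i,j,m\ge0$ with $m\le N$.
\end{enumerate}
If $X=\PP^k$ and these conditions hold, then $N$ can be chosen to depend only on $k$ and $q$.
\end{thm}

For $k=1$ condition (\ref{main}.1) is automatic, and we obtain the statement predicted by Pakovich. The fibred endomorphisms of $\PP^2$ are listed explicitly in \cite{DJ}.

Two self-maps are called \emph{equivalent} if one is obtained from the other by repeatedly replacing $a\circ b$ with $b\circ a$. Pakovich \cite{Prec} proved a finiteness theorem for equivalence classes of rational functions, and Theorem~\ref{main} yields one in every dimension.

\begin{cor}\label{recomp}
If $f$ is polarized and not parabolic, and no iterate of $f$ is fibred, then the maps equivalent to $f$ lie in finitely many birational conjugacy classes.
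\end{cor}

A finer invariant is the number $c(n)$ of irreducible components of the subvariety $f\iter{n}(x)=f\iter{n}(y)$ of $X\times X$. This is the rank of the monodromy group of $f\iter{n}$ as a permutation group. It is always at least $n+1$.

\begin{thm}\label{rank}
Let $f$ be a polarized endomorphism of $X$ which is not parabolic. Then $c(n)=O(n)$ if and only if $f$ is not virtually fibred. In this case $c(n)=\alpha n+\beta$ for all large $n$, where $\alpha,\beta$ are integers; and if $X=\PP^k$ then $\alpha$ is bounded in terms of $k$ and $q$.
\end{thm}

The same method applies to the varieties which arise when two orbits meet.

\begin{thm}\label{two}
Let $f$ and $\tilde f$ be endomorphisms of\/ $\PP^k$ of degree greater than one, neither of which is parabolic or virtually fibred. Then $f$ and $\tilde f$ have a common iterate if and only if the number of irreducible components of $f\iter{m}(x)=\tilde f\iter{n}(y)$ is unbounded as $m$ and $n$ vary.
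\end{thm}

The proofs have three steps. First we collect the ramification of all the iterates of $f$ into a single measure $\lambda$ on a space of valuations. Each backward orbit of the generic point of $X$ gives a conjugate of $\lambda$, and we show that distinct backward orbits give distinct measures, unless $f$ is parabolic or fibred. Next we compare the sheaves of differentials along different backward orbits. Their intersection has negative degree because the measures differ. We show that all of its subsheaves have negative degree too, since otherwise we can construct an invariant fibration. Finally, if an iterate of $f$ factors through $Y$, then the differentials of $Y$ lie in such an intersection. The tangent sheaf of $Y$ is therefore uniformly positive, and counting sections bounds the degree of $Y$.

The first step occupies Section~\ref{sec:ram}, and the second Section~\ref{sec:diff}. In Section~\ref{sec:main} we deduce the results stated above. Section~\ref{sec:related} mentions some questions which remain open. The count of sections is a version of a classical argument, and is given in the appendix.


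\section{Ramification in the tower of iterates}\label{sec:ram}

In this section we translate decompositions into Galois theory, construct the measure $\lambda$, and compute its stabilizer. The following notation is fixed for the rest of the paper.

\begin{itemize}
\item $f$ is a polarized endomorphism of $X$, with $A$ and $q$ as above; if $X=\PP^k$ then $A$ is a hyperplane
\item $K=\C(X)$, and $\Kb$ is an algebraic closure of $K$
\item $\sigma$ is an automorphism of $\Kb$ extending $f^*\colon K\to K$
\item $K_n=\sigma^{-n}(K)$ for $n\in\Z$, and $K_\infty=\bigcup_n K_n$
\item $G_n=\Gal(\Kb/K_n)$ for $n\in\Z\cup\{\infty\}$, so that $\sigma G_n\sigma^{-1}=G_{n-1}$
\item $G=\bigcup_n G_n$, topologized so that each $G_n$ with $n\in\Z$ is an open profinite subgroup
\end{itemize}

\subsection{General formalism}

The extension $K_n/K_0$ is a copy of the extension defined by $f\iter{n}$. A decomposition $f\iter{n}=a\circ b$ determines the intermediate field $L=b^*\C(Y)$, and every intermediate field arises in this way. The identities in (\ref{main}.2) say that $K_i\subseteq L\subseteq K_{i+m}$, where $i+m+j=n$. Thus (\ref{main}.2) is equivalent to the existence of $N$ such that
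\begin{equation}\label{fields}
\parbox{0.8\textwidth}{every finite extension $L$ of $K_0$ inside $K_\infty$ satisfies $K_i\subseteq L\subseteq K_{i+N}$ for some $i\ge0$.}
\end{equation}
Likewise, $f$ is fibred if and only if $\sigma(F)\subseteq F$ for some field $F$ between $\C$ and $K$ whose transcendence degree is neither $0$ nor $k$.

Call a subfield $F$ of $\Kb$ \emph{admissible} if it is a finite extension of some $K_n$. Let $X_n$ be the copy of $X$ with function field $K_n$, and let $X_F$ be the normalization of $X_n$ in $F$. Since $f$ is finite, $X_F$ does not depend on $n$. Neither does the numerical class $h$ on $X_F$ obtained by pulling back $q^nA$ from $X_n$. For a Weil divisor $D$ on $X_F$ we put
\[
\deg D=(h^{k-1}\cdot D)/(h^k).
\]
This degree is unchanged by pulling back to a larger field and by the action of $G$, and it is multiplied by $q$ under $\sigma$. A prime divisor on $X=X_0$ has degree at least $1/A^k$. Let $-\kappa$ be the degree of a canonical divisor of $X$, so that $\kappa=k+1$ when $X=\PP^k$. The ramification divisor of $X_{n+1}\to X_n$ has degree $\kappa q^{-n}-\kappa q^{-n-1}$; in particular $\kappa\ge0$.

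Let $\cP$ be the inverse limit of the discrete sets of prime divisors on the $X_F$. Equivalently, $\cP$ is the set of valuation rings of $\Kb$ lying over prime divisors of $X$. For a prime divisor $D$ on $X_F$, the set $[D]$ of points of $\cP$ over $D$ is compact and open, and $\Gal(\Kb/F)$ acts transitively on it. By a \emph{measure} on $\cP$ we mean a collection of finite signed Borel measures on the sets $[D]$ with $D\subset X$. We write $\norm{\cdot}$ for the total variation, which may be infinite.

A \emph{formal divisor} on $X_F$ is a real combination $B$ of prime divisors, possibly with infinite support. It defines a measure: if $E$ is a prime divisor on $X_{F'}$ with $F'\supseteq F$, then the mass of $[E]$ is $\deg E$ times the coefficient of $E$ in the pullback of $B$. We identify $B$ with this measure, and hence with its pullbacks. By transitivity,
\begin{equation}\label{invariant}
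\parbox{0.8\textwidth}{the formal divisors on $X_F$ are precisely the measures invariant under $\Gal(\Kb/F)$.}
\end{equation}
We let $G$ act on measures by pushforward, and we let $\sigma$ act by $q$ times pushforward. These actions extend the natural actions on divisors; for instance $\sigma B=f^*B$ when $B$ is a formal divisor on $X$.

Let $\lambda_F$ be the sum of all the prime divisors on $X_F$, and put $\lambda_n=\lambda_{K_n}$. If $F\subseteq F'$ then $\lambda_F-\lambda_{F'}$ is the ramification divisor of $X_{F'}\to X_F$. Hence the $\lambda_n$ decrease to a measure $\lambda\ge0$, and
\begin{equation}\label{lambda}
\norm{\lambda_n-\lambda}=\kappa q^{-n}\quad\text{ and }\quad\sigma\lambda=\lambda.
\end{equation}
The density of $\lambda_n$ with respect to $\lambda_0$ is the reciprocal of a ramification index when $n\ge0$, so the density of $\lambda$ takes values in $\{1,\frac12,\frac13,\dots,0\}$. For $g\in G$ put
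\[
\ell(g)=\norm{g\lambda-\lambda},\quad\text{ and let }\quad H=\{g\in G: g\lambda=\lambda\}.
\]
Since $G_n$ fixes $\lambda_n$, we have
\begin{equation}\label{length}
\ell(gg')\le\ell(g)+\ell(g'),\quad \ell(\sigma g\sigma^{-1})=q\,\ell(g),\quad \ell\le2\kappa q^{-n}\text{ on }G_n.
\end{equation}
Thus $\ell$ is continuous, and $H$ is a closed subgroup of $G$ which contains $G_\infty$ and is normalized by $\sigma$.

Suppose that $K'$ is a finite extension of $K$ with $\sigma^m(K')\subseteq K'$ for some $m\ge1$. Then $\sigma^m$ defines an endomorphism $f'$ of $X_{K'}$, which is polarized by the pullback of $A$. We call $f'$ a \emph{lift} of $f\iter{m}$; the case $K'=K$ is allowed.

\begin{lemma}\label{parabolic}
The following are equivalent: $f$ is parabolic; $\lambda$ is a formal divisor on $X$; the group $H$ is open. If a lift of an iterate of $f$ is parabolic, then so is $f$.
\end{lemma}

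\begin{proof}
The identity $\nu(f(D))=e_f(D)\nu(D)$ says that $B=\sum_D D/\nu(D)$ is fixed by $\sigma$. If $f$ is parabolic then $\norm{\lambda_0-B}$ is finite, so $\lambda_n-B=\sigma^{-n}(\lambda_0-B)$ tends to zero and $\lambda=B$. Conversely, if $\lambda$ is a formal divisor on $X$ then it has the form $\sum_D D/\nu(D)$, and \eqref{lambda} shows that $\nu$ has the required properties. Since $\sigma$ normalizes $H$, the group $H$ is open if and only if it contains $G_0$, so \eqref{invariant} gives the second equivalence.

The measure attached to a lift $f'$ is $\lim_n\sigma^{-mn}\lambda_{K'}$. This equals $\lambda$, because $\norm{\lambda_0-\lambda_{K'}}$ is finite. So if $f'$ is parabolic then $H$ contains the open group $\Gal(\Kb/K')$.
\end{proof}

Call a prime divisor $D$ on $X$ \emph{uneven} if the restriction of $\lambda$ to $[D]$ is not a multiple of $D$. By the lemma, uneven divisors exist exactly when $f$ is not parabolic.

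\begin{lemma}\label{uneven}
If $D$ is uneven, then infinitely many prime divisors occur in the iterated preimages of $D$.
\end{lemma}

\begin{proof}
Let $S$ be the set of these prime divisors, including $D$. The sets of components of $f^{-1}(D')$, for $D'\in S$, are disjoint nonempty subsets of $S$. If $S$ is finite, they are therefore singletons. Then each $X_n$ has just one prime divisor over $D$, so the restriction of each $\lambda_n$ to $[D]$ is a multiple of $D$, and the same holds for $\lambda$.
\end{proof}

The next lemma reduces \eqref{fields} to a bound on degrees.

\begin{lemma}\label{bounded}
For every $m$ there exists $N$ such that every field $L$ with $K_0\subseteq L\subseteq K_\infty$ and $[L:K_0]\le m$ lies in $K_N$. If $X=\PP^k$ then $N$ depends only on $k$ and $m$.
\end{lemma}

\begin{proof}
Let $B$ be the sum of those prime divisors $D$ on $X$ for which $(\lambda_0-\lambda)([D])\ge(\deg D)/m$. By \eqref{lambda} we have $\deg B\le m\kappa$, so the sum is finite. If $X_L\to X$ is ramified along a prime divisor $E$ over $D$, then
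\[
(\lambda_0-\lambda)([D])\ge(\lambda_0-\lambda_L)([E])\ge\deg E\ge(\deg D)/m.
\]
By purity of the branch locus, $X_L$ is therefore \'etale over $X_{\rm reg}\setminus B$. The fundamental group of this variety is finitely generated. When $X=\PP^k$ it is generated by $\deg B$ elements, by Zariski's theorem that a general line carries the fundamental group. Hence the number of isomorphism classes of extensions $L/K_0$ as in the lemma is at most some $N$ of the required kind.

The fields $L_i=K_0\,\sigma^i(L)$ with $i\ge0$ all satisfy the hypotheses on $L$, and $L_i=K_0$ if and only if $L\subseteq K_i$. There exist $i\ge0$ and $j>0$ with $i+j\le N$ such that $L_i\cong L_{i+j}$ over $K_0$. Now $L_{i+j}$ is a quotient of $L_i\otimes_{K,\sigma^j}K$, so comparing degrees shows that this tensor product is isomorphic to $L_i$. By induction $L_i\otimes_{K,\sigma^{jn}}K\cong L_i$ for every $n$. This field surjects onto $L_{i+jn}$, which is $K_0$ for large $n$. Thus $L_i=K_0$.
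\end{proof}

\begin{remark}
For $X=\PP^1$, Lemma~\ref{bounded} (with a bound depending also on $q$) is due to Pakovich; see \cite[\S4]{Ptame}.
\end{remark}

\subsection{The stabilizer of $\lambda$}

If $B=\sum c_i\dv(\varphi_i)$ is a real combination of principal divisors on some $X_F$, we put $\omega_B=\sum c_i\,d\varphi_i/\varphi_i$. This closed form depends only on $B$, because a function is determined by its divisor up to a constant. Its residues are the coefficients of $B$.

\begin{lemma}\label{forms}
Suppose $f$ is neither parabolic nor fibred. Let $\cV$ be an infinite-dimensional space of real divisors of finite support on $X$, with $f^*\cV\subseteq\cV$. Let $\cV_0\subseteq\cV$ consist of the real combinations of principal divisors.
\begin{enumerate}
\item[(\thethm.1)] The forms $\omega_B$ with $B\in\cV_0$ span an infinite-dimensional space over\/ $\C$.
\item[(\thethm.2)] There is a subfield $F\subseteq K$, with $[K:F]$ finite, which is fixed pointwise by every element of $G$ or $\Aut(X)$ that fixes all members of $\cV$.
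\end{enumerate}
\end{lemma}

\begin{proof}
The function field of the Albanese image of a resolution of $X$ is mapped into itself by $\sigma$, so this image has dimension $0$ or $k$. In the latter case $X$ has an effective canonical divisor, so $\kappa=0$ and $\lambda=\lambda_0$, contrary to Lemma~\ref{parabolic}. Thus the Albanese variety is trivial, and the divisor class group of $X$ is finitely generated. It follows that $\cV_0$ has finite codimension in $\cV$, and taking residues gives (\ref{forms}.1).

Consider all relations $\omega_{B_0}=\sum_{i=1}^r\varphi_i\,\omega_{B_i}$ with $B_i\in\cV_0$ and $\varphi_i\in K$ in which $\omega_{B_1},\dots,\omega_{B_r}$ are independent over $K$. Let $F$ be generated over $\C$ by all the coefficients $\varphi_i$. Then $F\ne\C$ by (\ref{forms}.1), and $\sigma(F)\subseteq F$ because $\sigma\omega_B=\omega_{f^*B}$. Since $f$ is not fibred, $[K:F]$ is finite. An automorphism fixing the $B_i$ fixes the $\omega_{B_i}$, and hence the $\varphi_i$.
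\end{proof}

\begin{prop}\label{stab}
If $f$ is neither parabolic nor fibred, then $H=G_\infty$. Moreover, there exists $\delta>0$ such that, for $g\in G$ and $n\in\Z$,
\begin{equation}\label{gap}
\ell(g)<\delta q^{-n}\quad\text{ implies }\quad g\in G_n.
\end{equation}
\end{prop}

\begin{proof}
We begin by showing that, for some $\delta>0$,
\begin{equation}\label{small}
\ell(g)<\delta\quad\text{ implies }\quad g\in G_0H.
\end{equation}
The set $G_{-1}\setminus G_0H$ is compact and disjoint from $H$, so $\ell$ is bounded below on it by some $\delta>0$. Since $\ell$ is constant on cosets $gH$, we have $\ell\ge\delta$ on $G_{-1}H\setminus G_0H$. Conjugating by $\sigma^j$ gives $\ell\ge q^j\delta$ on $G_{-j-1}H\setminus G_{-j}H$. These sets, for $j\ge0$, cover $G\setminus G_0H$, which proves \eqref{small}.

Pick $s$ with $2\kappa q^{-s}<\delta$. If $g\in G_s\cup H$ then $\ell<\delta$ on $Hg$, so $G_0Hg\subseteq G_0H$ by \eqref{small}. Thus $G_0H$ contains the group generated by $G_s$ and $H$. Conjugating by $\sigma^s$, we find that the group $V$ generated by $G_0$ and $H$ lies in $G_{-s}H$. Therefore $V\lambda$ is contained in $G_{-s}\lambda$, which by \eqref{length} is compact for the total variation distance.

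Let $D$ be an uneven divisor, and let $\cQ\subseteq\cP$ be the union of the $V$-translates of $[D]$. Since $V\supseteq G_0$, this is a union of sets $[D']$ with $D'\subset X$. We claim that the union is finite. Let $\xi$ be the restriction of $\lambda$ to $\cQ$. The measures on $\cQ$ at finite distance from $\xi$ form an affine Banach space, on which $V$ acts by affine isometries, and the closed convex hull of $V\xi$ is compact. By Kakutani's fixed point theorem for equicontinuous groups of affine maps \cite[Ch.~5]{Rudin}, this hull contains a $V$-invariant measure $\eta$. Since $D$ is uneven, \eqref{invariant} gives $\eta\ne\xi$. Hence $|\xi-\eta|$ is a nonzero finite positive measure, and its $V$-orbit is again relatively compact. A second application of Kakutani's theorem gives a $V$-invariant positive measure $B$ on $\cQ$ with the same total mass as $|\xi-\eta|$.

A $V$-invariant measure on $\cQ$ is determined by its restriction to $[D]$, and this restriction is a multiple of $D$. Thus $\eta$ is a multiple of $B$, so $\eta$ and $\xi$ have finite mass. By \eqref{lambda}, also $\lambda_0(\cQ)$ is finite. Since $\lambda_0([D'])\ge1/A^k$ for every $D'$, the claim follows.

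We now know that $B$ is an effective real divisor of finite support on $X$, which involves $D$ and is fixed by $H$. Since $\sigma$ normalizes $H$, all the divisors $(f^*)^nB$ with $n\ge0$ are fixed by $H$. By Lemma~\ref{uneven} they span an infinite-dimensional space. So (\ref{forms}.2) shows that the elements of $H$ have only finitely many restrictions to $K$. In other words $H\cap G_0$ has finite index in $H$, whence $H\subseteq G_{-j}$ for some $j$. Conjugating by powers of $\sigma$ gives $H\subseteq G_n$ for all $n$, so $H=G_\infty$. Finally, \eqref{gap} follows from \eqref{small} and \eqref{length}.
\end{proof}


\section{Invariant spaces of differentials}\label{sec:diff}

Let $\Omega=\Omega_{\Kb/\C}$. This is a $k$-dimensional vector space over $\Kb$, on which $G$ and $\sigma$ act semilinearly. In this section we attach a canonical degree to each subspace of $\Omega$, and we show that it is negative for proper nonzero subspaces unless there is a fibration.

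\subsection{Lattices}

A \emph{lattice} on $X_F$ is a reflexive coherent subsheaf $M$ of rank $k$ of the constant sheaf $\Omega_{F/\C}$. It is determined by its stalks at the prime divisors. We identify $M$ with its reflexive pullbacks. For a subspace $U\subseteq\Omega$, let $\deg_M U$ be the degree of the sheaf $U\cap M$, computed over any admissible field over which both are defined. Put
\[
\deg M=\deg_M\Omega\quad\text{ and }\quad\mu(M)=\max_{U\ne0}\frac{\deg_M U}{\dim U}.
\]
By uniqueness of the Harder--Narasimhan filtration and Galois descent, $\mu(M)$ is the usual maximal slope of the sheaf $M$ on $X_F$. Comparing lengths at each prime divisor shows that
\begin{gather}
0\le\deg_{M'}U-\deg_MU\le\deg M'-\deg M\quad\text{ if }M\subseteq M',\label{mono}\\
\deg_M(U+U')+\deg_M(U\cap U')\ge\deg_MU+\deg_MU'.\label{super}
\end{gather}
We will use two standard theorems about torsion-free sheaves on normal projective varieties in characteristic zero. Tensor products of slope-semistable sheaves are semistable modulo torsion \cite[Thm.~3.1.4]{HL}. And, by Flenner's theorem, a semistable sheaf remains semistable on a general complete intersection curve cut out by hypersurfaces of sufficiently large degree \cite[Thm.~7.1.1]{HL}.

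Let $\Lambda_F$ be the lattice of forms which are regular at every prime divisor of $X_F$, and put $\Lambda_n=\Lambda_{K_n}$. Then $\Lambda_F\subseteq\Lambda_{F'}$ when $F\subseteq F'$, and $\deg\Lambda_n=-\kappa q^{-n}$. To describe these lattices locally, let $z$ be a uniformizer at a prime divisor $D$ on $X$, and let $z_2,\dots,z_k\in K$ restrict to a transcendence basis of $\C(D)$. Suppose $B$ is a formal divisor with rational coefficients on some $X_F$, such that $0\le B\le\lambda_0$ and $\lambda_0-B$ has finite support. Let $\Lambda(B)$ be the lattice which has the basis
\begin{equation}\label{basis}
z^b\,dz/z,\quad dz_2,\quad\dots,\quad dz_k
\end{equation}
at each point of $[D]$ where $B$ has density $b$ with respect to $\lambda_0$. At such a point $\Lambda(B)$ consists of the logarithmic forms whose coefficient of $dz/z$ is divisible by $z^b$, so it is independent of the coordinates.

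If $y$ is a uniformizer at a prime divisor of $X_F$ having ramification index $e$ over $D$, then $dz/z-e\,dy/y$ is regular there. It follows that $\Lambda(\lambda_F)=\Lambda_F$ for $F\supseteq K$. It also follows that, if $B\le\lambda_1$, then we get the same lattice $\Lambda(B)$ by using $X_1$ in place of $X$. From \eqref{basis} and \eqref{lambda} we read off
\begin{equation}\label{meet}
\Lambda(B)\cap\Lambda(B')=\Lambda(\max(B,B')),\qquad \deg\Lambda(B)=-\norm{B-\lambda}\ \text{ if }B\ge\lambda.
\end{equation}

Now let $U\subseteq\Omega$ be defined over $K$. We say $D$ is \emph{$U$-invariant} if $U$ contains a form over $K$ having a logarithmic pole with nonzero residue along $D$. Let $\cP_U$ be the union of the corresponding sets $[D]$. The coefficients of $dz/z$ in the logarithmic forms of $U$ make up an ideal of $\cO_{X,D}$. This is the unit ideal if $D$ is $U$-invariant, and is contained in $(z)$ otherwise. Hence
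\begin{equation}\label{degU}
\deg_{\Lambda(B)}U=\deg_{\Lambda_0}U+(\lambda_0-B)(\cP_U).
\end{equation}

For an arbitrary subspace $U\subseteq\Omega$ we define, in the manner of Tate's canonical height,
\[
d(U)=\lim_{n\to\infty}\deg_{\Lambda_n}U.
\]
By \eqref{mono} the limit exists, and it is bounded above independently of $U$. Since $d(\sigma U)=q\,d(U)$, it follows that $d(U)\le0$ for every $U$. We say $U$ is \emph{null} if $d(U)=0$. Every $\sigma$-invariant subspace is null, including $\Omega$. By \eqref{super}, sums and intersections of null subspaces are null.

\subsection{Invariant subspaces and fibrations}

\begin{prop}\label{distribution}
Suppose $f$ is not parabolic, and $\sigma U=U$ for some subspace $0\ne U\subsetneq\Omega$ defined over $K$. Then $f$ is fibred.
\end{prop}

\begin{proof}
Assume that $f$ is not fibred. First suppose some uneven divisor $D$ is $U$-invariant. By pulling back forms, we see that all components of the iterated preimages of $D$ are $U$-invariant. By Lemma~\ref{uneven} we may apply Lemma~\ref{forms} to their span $\cV$. For $B\in\cV_0$, the form $\omega_B$ is congruent modulo $U$ to a regular form at each prime divisor. It therefore gives a global section of the reflexive hull of $\Lambda_0/(U\cap\Lambda_0)$. The space of such sections is finite-dimensional, so by (\ref{forms}.1) the closed forms over $K$ lying in $U$ make up an infinite-dimensional space over $\C$. Thus there is a relation $\omega_0=\sum_{i=1}^r\varphi_i\omega_i$ among such forms in which $\omega_1,\dots,\omega_r$ are independent over $K$ and some $\varphi_i\in K$ is nonconstant. Differentiating gives $\sum d\varphi_i\wedge\omega_i=0$, so each $d\varphi_i$ is in the span of $\omega_1,\dots,\omega_r$. The field $\{\varphi\in K: d\varphi\in U\}$ therefore has transcendence degree between $1$ and $\dim U$. It is mapped into itself by $\sigma$, a contradiction.

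Hence no uneven divisor is $U$-invariant. Let $\lambda^+$ be the least formal divisor on $X$ with $\lambda^+\ge\lambda$. Its coefficients lie in $\{1,\frac12,\dots,0\}$, and by \eqref{lambda} all but finitely many of them are $1$. Put $M=\Lambda(\lambda^+)$. Since $f$ is not parabolic, $\lambda^+\ne\lambda$, so $\deg M<0$ by \eqref{meet}. On the other hand $\lambda^+=\lambda$ on $\cP_U$, so \eqref{degU} gives $\deg_MU=d(U)=0$.

Let $T$ be the lattice dual to $M$, inside the space $\Theta$ of derivations of $\Kb/\C$. Let $\cG\subseteq\Theta$ be the part of the Harder--Narasimhan filtration of $T$ on which the slopes are positive. Then $\cG\ne0$ since $\deg T>0$, and $\cG\ne\Theta$ since $T$ has a nonzero quotient of degree $-\deg_MU=0$. Also $\cG$ is defined over $K$, because $T$ is $G_0$-invariant. Note that $\cG$ contains every subspace all of whose slopes with respect to $T$ are positive. Now $\sigma^{-1}\lambda^+$ is the least formal divisor on $X_1$ which dominates $\lambda$, so $\sigma^{-1}\lambda^+\le\lambda^+$. Thus $M\subseteq\sigma^{-1}M$ and $\sigma^{-1}T\subseteq T$. The slopes of $\sigma^{-1}\cG$ are positive with respect to $\sigma^{-1}T$, and so also with respect to $T$. Therefore $\sigma^{-1}\cG=\cG$.

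Next we show that $\cG$ is closed under the Lie bracket. The bracket induces a $\Kb$-linear map $\bigwedge^2\cG\to\Theta/\cG$. At a prime divisor where $\lambda^+$ has coefficient $b$, the lattice $T$ has the basis $z^{1-b}\partial_z,\partial_{z_2},\dots,\partial_{z_k}$. These derivations commute, and they preserve the valuation ring $R$ of $K(z^b)$ over this divisor. So their $R$-span $T'$ is closed under the bracket. Since $\cG$ is defined over $K$, the module $\cG\cap T$ is generated by $\cG\cap T'$. We thus obtain, in codimension one, a map of sheaves $\bigwedge^2(\cG\cap T)\to T/(\cG\cap T)$. All slopes of the source are positive and no slope of the target is, so the map is zero.

Thus $\cG$ is a foliation on $X$. Since $T$ is contained in the tangent sheaf $\Lambda_0^\vee$, all slopes of $\cG\cap\Lambda_0^\vee$ are positive. Campana and P\u aun \cite[Thm.~1.1]{CP}, extending work of Bogomolov and McQuillan \cite{BM}, proved that a foliation on a projective manifold has algebraic leaves if its minimal slope with respect to some movable curve class is positive. We apply this on a resolution of $X$, using the pullback of $A^{k-1}$, for which the exceptional divisors have degree zero. It follows that the functions in $K$ killed by $\cG$ form a field of transcendence degree $k-\dim\cG$. This field is mapped into itself by $\sigma$, which is again a contradiction.
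\end{proof}

\begin{remark}
The first paragraph of this proof is the argument of Darboux and Jouanolou \cite{Jou}. Invariant foliations and webs on surfaces were classified by Favre and Pereira \cite{FP1,FP2}. Pfaff equations invariant under an endomorphism of a manifold with Picard group $\Z$ were studied, by means of their invariant hypersurfaces, in \cite[\S9]{LPRT}.
\end{remark}

\subsection{Null subspaces}

\begin{prop}\label{null}
Suppose $f$ is not parabolic, and let $0\ne U\subsetneq\Omega$ be null. Then $f$ is virtually fibred. If $U$ is $G_\infty$-invariant, then some iterate of $f$ is fibred.
\end{prop}

\begin{proof}
Put $E=K_\infty$ if $U$ is $G_\infty$-invariant, and $E=\Kb$ otherwise. In both cases $U$ is defined over $E$, and $\sigma(E)=E$. We first find a proper nonzero subspace of $\Omega_{E/\C}$ which is invariant under a power of $\sigma$. Until this is done, all subspaces and linear maps are taken over $E$.

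The sum of the minimal nonzero null subspaces is $\sigma$-invariant, so we may assume that it is the whole space. A minimal null subspace either lies in a given null subspace or meets it trivially. Hence $U$ has a null complement $U'$.

Let $\cA$ be the set of endomorphisms $a$ of $\Omega_{E/\C}$ such that $a\Lambda_n\subseteq\Lambda_n(D_n)$ for some effective divisors $D_n$ with $\deg D_n\to0$. This is a $\C$-algebra, and it is normalized by $\sigma$. For $a\in\cA$, the polar divisor of $\tr(a)$ is at most $D_n$ for every $n$, so $\tr(a)\in\C$. Consequently the characteristic polynomial of $a$ has constant coefficients. The sublattice $(U\cap\Lambda_n)\oplus(U'\cap\Lambda_n)$ of $\Lambda_n$ contains $\Lambda_n(-D_n)$, where $D_n$ is the divisor recording its colength. Here $\deg D_n\to d(\Omega)-d(U)-d(U')=0$. So $\cA$ contains the projection onto $U$ along $U'$, and in particular $\cA\ne\C$.

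Let $J$ be the kernel of the form $\tr(aa')$ on the $E$-algebra spanned by $\cA$. This is an ideal consisting of nilpotent elements, so it is nilpotent. If $J\ne0$, then $J\Omega_{E/\C}$ is a proper nonzero $\sigma$-invariant subspace. If $J=0$, choose a basis $a_1,\dots,a_r\in\cA$ of this $E$-algebra. Then $a\mapsto(\tr(aa_i))_i$ embeds $\cA$ in $\C^r$. So conjugation by $\sigma$ has an eigenvector $a$ among the elements of $\cA$ of trace zero. Then $a$ is not a scalar, its eigenvalues are in $\C$, and $\sigma$ permutes its eigenspaces. Any one of these eigenspaces will serve.

So let $W$ be a proper nonzero subspace, defined over $E$, with $\sigma^mW=W$. Let $K'$ be generated over $K$ by the ratios of the Pl\"ucker coordinates of $W$ in a basis of $\Omega_{K/\C}$. This field is independent of the basis, and $\sigma^m$ takes one such basis to another, so $\sigma^m(K')\subseteq K'$. The resulting lift of $f\iter{m}$ is not parabolic by Lemma~\ref{parabolic}, so it is fibred by Proposition~\ref{distribution}. If $E=K_\infty$ then $W$ is defined over some $K_n$, and hence over $K_{n-mj}$ for all $j$. In this case $K'=K$, and $f\iter{m}$ itself is fibred.
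\end{proof}

Null subspaces will arise in the following way. Let $M_\bullet$ be an increasing sequence of lattices with $M_n\subseteq\Lambda_n$ for $n\ge0$, and put $d_M(U)=\lim_n\deg_{M_n}U$. Then $d_M(U)\le d(U)\le0$, and $d_M$ satisfies \eqref{super}. So there is a largest subspace $U(M_\bullet)$ on which $d_M$ vanishes, and it is null.

\begin{lemma}\label{attain}
If $U(M_\bullet)=0$, then there exists $\tau>0$ such that $\mu(M_n)\le-\tau$ for all $n$.
\end{lemma}

\begin{proof}
Since $\deg_{M_n}U\le d_M(U)$, it suffices to show that $d_M$ is bounded away from zero on nonzero subspaces. If it is not, let $u>0$ be the largest dimension in which the supremum of $d_M$ is zero. Choose $\epsilon>0$ such that $d_M\le-2\epsilon$ in all larger dimensions. If $U$ and $U'$ have dimension $u$ and $d_M(U),d_M(U')>-\epsilon$, then \eqref{super} gives $d_M(U+U')>-2\epsilon$, so $U=U'$. Thus the supremum in dimension $u$ is attained, contradicting $U(M_\bullet)=0$.
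\end{proof}


\section{Combining ramification with differentials}\label{sec:main}

We now put together Propositions~\ref{stab} and \ref{null}. For $g\in G_0$ and $\gamma_1,\dots,\gamma_k\in G_0$, consider the lattices
\begin{equation}\label{Mn}
M_n=\Lambda_n\cap\gamma_1g\Lambda_n\cap\dots\cap\gamma_kg\Lambda_n.
\end{equation}
For $n'\ge n$, the quotient $M_{n'}/M_n$ embeds in a sum of $k+1$ conjugates of $\Lambda_{n'}/\Lambda_n$. So \eqref{mono} gives
\begin{equation}\label{error}
0\le\mu(M_{n'})-\mu(M_n)\le(k+1)\kappa q^{-n}.
\end{equation}

\begin{prop}\label{negative}
Suppose $f$ is not parabolic and no iterate of $f$ is fibred. Then there exists $\tau>0$ with the following property: for each $g\in G_0\setminus G_1$ there are $\gamma_1,\dots,\gamma_k\in G_\infty$ such that $\mu(M_n)\le-\tau$ for all $n\ge0$. If $f$ is not virtually fibred, we may require that every $\gamma_i$ is $1$. In both assertions, if $X=\PP^k$ then $\tau$ can be chosen to depend only on $k$ and $q$.
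\end{prop}

\begin{proof}
Pick $g\in G_0\setminus G_1$, and put $U=U(\Lambda_\bullet\cap g\Lambda_\bullet)$. The positive measures $\lambda_0-\lambda$ and $\lambda_0-g\lambda$ have the same mass, so \eqref{meet} gives
\begin{equation}\label{half}
\lim_{n\to\infty}\deg(\Lambda_n\cap g\Lambda_n)=-\norm{\max(\lambda,g\lambda)-\lambda}=-\tfrac12\norm{g\lambda-\lambda}.
\end{equation}
This is negative by Proposition~\ref{stab}, so the null subspace $U$ is proper. If $f$ is not virtually fibred, then $U=0$ by Proposition~\ref{null}, and we take $\gamma_i=1$. In any case $\bigcap_{\gamma\in G_\infty}\gamma U$ is proper, null and $G_\infty$-invariant, so it is zero by the same proposition. Choose $\gamma_1,\dots,\gamma_k\in G_\infty$ with $\bigcap_i\gamma_iU=0$. Since $M_n\subseteq\gamma_i(\Lambda_n\cap g\Lambda_n)$, we have $U(M_\bullet)\subseteq\gamma_iU$ for each $i$. So Lemma~\ref{attain} provides a constant $\tau$ which works for $g$. Now $M_n$ depends on $g$ only through the coset $gG_n$. By \eqref{error}, the same $\gamma_i$ and the constant $\tau/2$ work on a neighborhood of $g$. Since $G_0\setminus G_1$ is compact, one constant works for all $g$.

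It remains to prove uniformity on $\PP^k$. By noetherian induction, it suffices to find a constant which works on a dense open subset of any given irreducible subvariety $S$ of the space of endomorphisms given by forms of degree $q$. Let $f_\eta$ be the geometric generic member of $S$. Its ground field is abstractly isomorphic to $\C$, so what we have proved applies to it. Each of the conditions of being parabolic, having a fibred iterate, and being virtually fibred is witnessed by finitely many divisors, varieties and maps. If $f_\eta$ satisfies one of the excluded conditions, then so do all members of a dense open subset of $S$, and there is nothing to prove.

Otherwise, let $\tau$ work for $f_\eta$, and choose $n\ge1$ with $(k+1)^2q^{-n}\le\tau/2$. The Galois closure $\hat K_n$ of $K_n/K_0$ has degree at most $(q^{kn})!$. By Lemma~\ref{bounded}, there exists $N\ge n$ such that $\hat K_n\cap K_\infty\subseteq K_N$ for every member of $S$. Then $G_\infty$ and $G_N$ have the same image in $\Gal(\hat K_n/K_0)$. Thus the assertion
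\[
\parbox{0.85\textwidth}{for each $g\in G_0\setminus G_1$ there exist $\gamma_1,\dots,\gamma_k\in G_\infty$ with $\mu(M_n)\le-\tau$,}
\]
for our one value of $n$, is unchanged if we replace $G_\infty$ by $G_N$. In this form it involves only the Galois closure of $f\iter{N}$ and finitely many sheaves on it. After replacing $S$ by a finite cover of an open subset, the Galois closure for $f_\eta$, its group action and these sheaves extend to flat families over $S$ whose fibers are the corresponding objects for the members of $S$. The maximal slope in such a family is constant on a dense open subset \cite[Thm.~2.3.2]{HL}. So the assertion holds on a dense open subset, and there \eqref{error} shows that $\tau/2$ works. The same argument applies when we require $\gamma_i=1$.
\end{proof}

The following lemma, which is proved in the appendix, converts negative slopes into bounds on degrees. Put $\epsilon_k=(2^kk!)^{-2}$.

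\begin{lemA}
Let $X$ be a normal projective variety of dimension $k$, with an ample divisor $A$. Let $Y$ be the normalization of an irreducible subvariety $Z\subseteq X\times X$. Assume that the projections $\pi_1,\pi_2\colon Y\to X$ are finite and surjective, and that $\pi_2^*A$ is numerically equivalent to $\rho\,\pi_1^*A$ with $0<\rho\le1$. Suppose the lattice $M=\pi_1^*\Omega_X\cap\pi_2^*\Omega_X$ has maximal slope at most $-t<0$, where degrees are taken with respect to $\pi_1^*A$ and are normalized so that $\pi_1^*A$ has degree one. Then $\deg(\pi_1)\ge\epsilon_kt^kA^k$.
\end{lemA}

For the converse statements we need the degrees of the fields coming from a fibration.

\begin{lemma}\label{fibration}
If $f$ is fibred, then there is a field $L$ with $K_0\subseteq L\subseteq K_\infty$ such that $K_1\not\subseteq L$ and both $[L:K_0]$ and $[K_\infty:L]$ are infinite.
\end{lemma}

\begin{proof}
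Let $F\subseteq K$ satisfy $\sigma(F)\subseteq F$ and have transcendence degree $b$, with $0<b<k$. We may assume that $F$ is algebraically closed in $K$. Let $\pi$ and $u$ be the corresponding fibration and map of the base. The formula of Dinh and Nguy\^en \cite{DN} for dynamical degrees says that $d_p(f)=\max_jd_j(u)\,d_{p-j}(f|\pi)$, where $0\le j\le b$ and $0\le p-j\le k-b$. Since $d_p(f)=q^p$, we get $d_b(u)\le q^b$ and $d_{k-b}(f|\pi)\le q^{k-b}$, and the product of these two numbers is $q^k$. So $\deg(u)=q^b$.

Put $F_n=\sigma^{-n}(F)$ and $F_\infty=\bigcup_nF_n$, and let $L=KF_\infty$. Since $F_n$ is algebraically closed in $K_n$, the fields $K_n$ and $F_\infty$ are linearly disjoint over $F_n$. Hence $[KF_n:K]=q^{bn}$ and $[K_nL:L]=[K_n:KF_n]=q^{(k-b)n}$ for $n\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume (\ref{main}.1), and let $\tau$ be as in Proposition~\ref{negative}. Let $L$ be a finite extension of $K_0$ in $K_\infty$, and let $i$ be maximal with $K_i\subseteq L$. To prove \eqref{fields} we may replace $L$ by $\sigma^i(L)$, and so assume that $K_0\subseteq L\subseteq K_n$ but $K_1\not\subseteq L$. Then some $g\in G_0\setminus G_1$ fixes $L$ pointwise. Choose $\gamma_1,\dots,\gamma_k\in G_\infty$ as in the proposition. Each $\gamma_jg$ fixes $L$, so $\Lambda_L\subseteq M_n$ and $\mu(\Lambda_L)\le-\tau$.

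Apply Lemma~A to the diagonal in $X_L\times X_L$ and the pullback of $A$ to $X_L$. We obtain $1\ge\epsilon_k\tau^k[L:K_0]$. Now Lemma~\ref{bounded} gives $L\subseteq K_N$, where $N$ is independent of $L$, and depends only on $k$ and $q$ if $X=\PP^k$.

Conversely, suppose $f\iter{m}$ is fibred. By Lemma~\ref{fibration}, there are finite extensions $L$ of $K_0$ in $K_\infty$, of arbitrarily large degree, which do not contain $K_m$. If \eqref{fields} held, they would all lie in $K_{m+N}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{recomp}]
If $u\colon Y\dashrightarrow Y$ is obtained from $f$ by $n$ replacements, then by induction there is a decomposition $f\iter{n}=a\circ b$ through $Y$ with $b\circ f=u\circ b$. So $u^*$ is identified with the restriction of $\sigma$ to the corresponding field $L$. The fields $L$ and $\sigma^i(L)$ give birationally conjugate maps, so by \eqref{fields} we may assume $K_0\subseteq L\subseteq K_N$. There are only finitely many such fields.
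\end{proof}

\begin{proof}[Proof of Theorem~\ref{rank}]
Since $X$ is normal, the Galois group acts transitively on each fiber of the Galois closure of $X_n\to X_0$. Hence the irreducible components of $f\iter{n}(x)=f\iter{n}(y)$ correspond to the double cosets $G_ngG_n$ in $G_0$. The component belonging to $g$ has normalization $X_F$ with $F=K_n\,g(K_n)$, and the degree of its first projection is the number of cosets of $G_n$ in $G_ngG_n$. Exactly $c(n-1)$ of the double cosets lie in $G_1$. So $c(n)-c(n-1)$ is the number of double cosets in $G_0\setminus G_1$, and this is nondecreasing in $n$.

Suppose $f$ is not virtually fibred, and pick $g\in G_0\setminus G_1$. By Proposition~\ref{negative} we have $\mu(\Lambda_n\cap g\Lambda_n)\le-\tau$. Both projections of the component belonging to $g$ pull $A$ back to the class $q^{-n}h$, so Lemma~A applies with $t=\tau q^n$. Thus $G_ngG_n$ contains at least $\epsilon_k\tau^kq^{kn}$ of the $q^{kn}$ cosets of $G_n$ in $G_0$. It follows that $c(n)-c(n-1)\le1/(\epsilon_k\tau^k)$, so this difference is eventually constant and is bounded as asserted.

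Conversely, suppose $f$ is virtually fibred and $c(n)=O(n)$. After replacing $f$ by an iterate and choosing $\sigma$ suitably, we may assume that $f$ has a fibred lift $f'$, with function field $K'$. Put $K'_\infty=\bigcup_n\sigma^{-n}(K')$, which has degree at most $[K':K]$ over $K_\infty$. Since $c(n)-c(n-1)$ is eventually constant, for $g\in G_0\setminus G_1$ the decreasing sequence of sets $G_ngG_n$ stabilizes. By compactness its intersection is $G_\infty gG_\infty$, which is therefore open. Conjugating by powers of $\sigma$ shows that $G_\infty gG_\infty$ is open for all $g\in G\setminus G_\infty$.

Let $L$ be the field given by Lemma~\ref{fibration} for $f'$, and put $W=\Gal(\Kb/L)$. Since $[K'_\infty:L]$ is infinite, $L$ does not contain $K_\infty$, so $W$ contains some $g\notin G_\infty$. Also $W$ contains a subgroup of finite index in $G_\infty$. Thus finitely many two-sided translates of the closed group $W$ cover the open set $G_\infty gG_\infty$, so $W$ is open. This is impossible, since $[L:K']$ is infinite.
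\end{proof}

For the proof of Theorem~\ref{two} we need one further finiteness result.

\begin{lemma}\label{symmetry}
Let $X=\PP^k$, and suppose $f$ is neither parabolic nor fibred. Let $\Gamma$ be the group of automorphisms $\psi$ of $\Kb$ which restrict on $K$ to an element of $\Aut(\PP^k)$, and whose pushforward fixes $\lambda$. Then the image of\/ $\Gamma$ in $\Aut(\PP^k)$ is finite.
\end{lemma}

\begin{proof}
Each $\psi\in\Gamma$ normalizes $G_0$ and satisfies $\ell(\psi^{-1}g\psi)=\ell(g)$ for $g\in G_0$. By \eqref{length} and \eqref{gap}, there exists $s$ such that $\psi^{-1}G_{j+s}\psi\subseteq G_j$ for all $j\ge0$. In other words, $K_0\subseteq\psi(K_j)\subseteq K_{j+s}$. Hence the subgroup $\Gamma_j$ preserving each of $K_0,\dots,K_j$ has finite index in $\Gamma$. It acts compatibly on $X_0,\dots,X_j$.

Among the uneven divisors $D$, consider those for which the positive number $(\lambda_0-\lambda)([D])$ is largest. By \eqref{lambda} they form a finite nonempty set; let $P$ be their union. The copy of $P$ on $X_i$ is defined in the same way from $\lambda_i$ and $\lambda$, so $\Gamma_j$ preserves it when $0\le i\le j$. Thus $\Gamma_j$, acting on $X_j\cong\PP^k$, permutes the components of $P_j=\bigcup_{i=0}^j(f\iter{i})^{-1}(P)$. The elements of $\Aut(\PP^k)$ which fix every component of $P_j$ form a Zariski closed subgroup. These subgroups decrease with $j$, so they stabilize, and by Lemma~\ref{uneven} and (\ref{forms}.2) they are eventually finite. So for large $j$ the group $\Gamma_j$ acts on $K_j$, and hence on $K_0$, through a finite quotient.
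\end{proof}

\begin{proof}[Proof of Theorem~\ref{two}]
If $f$ and $\tilde f$ have a common iterate, then the number of components is unbounded because $c(n)\ge n+1$. Conversely, assume that it is unbounded. We mark the objects attached to $\tilde f$ with a tilde. Both maps give the same space $\cP$, the same degrees of divisors, and the same $\kappa$. Let $n(m)$ be the least $n\ge0$ with $\tilde q^{\,n}\ge q^m$.

We claim that $g\tilde\lambda=\lambda$ for some $g\in G_0$. Suppose not, and for $g\in G_0$ put $M_m=\Lambda_m\cap g\tilde\Lambda_{n(m)}$. As in \eqref{half}, we have $\deg M_m\to-\frac12\norm{g\tilde\lambda-\lambda}<0$. So $U(M_\bullet)$ is proper, and it is zero by Proposition~\ref{null}. The lattice $M_m$ depends only on the coset $g\tilde G_{n(m)}$, and $\mu(M_{m'})-\mu(M_m)\le2\kappa q^{-m}$ for $m'\ge m$. Thus Lemma~\ref{attain} and the compactness of $G_0$ give $\tau>0$ with $\mu(M_m)\le-\tau$ for all $g$ and $m$. We may now apply Lemma~A, with $t=\tau q^m$ and $\rho=q^m/\tilde q^{\,n(m)}$, to any component of $f\iter{m}(x)=\tilde f\iter{n(m)}(y)$. Its first projection has degree at least $\epsilon_k\tau^kq^{km}$. The sum of these degrees is $\tilde q^{\,kn(m)}\le\tilde q^{\,k}q^{km}$, so the number of components is bounded for the pairs $(m,n(m))$. This number is nondecreasing in each of $m$ and $n$, so it is bounded for all pairs, a contradiction.

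Replacing $\tilde\sigma$ by $g\tilde\sigma g^{-1}$, which also extends $\tilde f^*$, we may assume $\tilde\lambda=\lambda$. Then $\tilde\ell=\ell$ on $G_0$. Applying \eqref{length} and \eqref{gap} to both maps, we find $s$ such that
\[
K_{m-s}\subseteq\tilde K_{n(m)}\subseteq K_{m+s}\quad\text{ for all }m\ge s.
\]
So $\theta_m=\sigma^m\tilde\sigma^{-n(m)}$ maps $K$ onto a field between $K_{-s}$ and $K_s$. For $m$ in some infinite set $I$, this is the same field $F$, and each $\theta_m$ induces an isomorphism between $\PP^k$ and $X_F$. Fix $m_0\in I$, and put $\psi_m=\theta_{m_0}^{-1}\theta_m$ for $m\in I$. Then $\psi_m$ induces an automorphism of $\PP^k$, so its pushforward fixes $\lambda_0$. By \eqref{lambda}, its pushforward multiplies $\lambda$ by a constant. This constant is $1$, since $\lambda_0$ has infinite mass while $\lambda_0-\lambda$ has finite mass. Thus $\psi_m\in\Gamma$.

By Lemma~\ref{symmetry}, there are $m<m'$ in $I$, with $n(m)<n(m')$, such that $\theta_m$ and $\theta_{m'}$ agree on $K$. Evaluating both at $\tilde\sigma^{n(m')}(\varphi)$ for $\varphi\in K$, we get $\tilde\sigma^{n(m')-n(m)}(\varphi)=\sigma^{m'-m}(\varphi)$. Hence $\tilde f\iter{n(m')-n(m)}=f\iter{m'-m}$.
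\end{proof}

\begin{remark}
The number $c(n)$ counts the orbits of the monodromy group on pairs of points, and an analysis of orbits on pairs is also the main step in \cite{Zhang}. The final pigeonhole argument above is modeled on Pakovich's proof that two tame rational functions have a common iterate if each iterate of one is a left factor of an iterate of the other \cite[\S4]{Ptame}.
\end{remark}

\begin{example}
Parabolic maps must be excluded from all three theorems. For $f(z)=z^6$, the decompositions $f\iter{n}=z^{2^n}\circ z^{3^n}$ violate (\ref{main}.2), and $c(n)=6^n$. With $\tilde f(z)=z^2$, the curve $f\iter{n}(x)=\tilde f\iter{n}(y)$ has $2^n$ components, although $f$ and $\tilde f$ have no common iterate.
\end{example}


\section{Related topics}\label{sec:related}

\subsection{Explicit bounds}
The constant $N$ in Theorem~\ref{main} comes from compactness and noetherian induction, and we have no estimate for it. For polynomials the bound in \cite{ZM} is logarithmic in the degree, and this cannot be improved. We do not know whether a bound of the form $O_k(\log q)$ holds on $\PP^k$.

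\subsection{Fibred maps}
We have not described the decompositions of iterates of fibred maps. If $u$ is a rational function which is not parabolic, then Theorem~\ref{rank} shows that $c(n)$ has order $n^k$ for the map $u\times\dots\times u$ of $(\PP^1)^k$. It seems likely that $c(n)$ grows polynomially whenever no base or fiber of an invariant fibration, on any finite cover, behaves like a parabolic map.

\subsection{Intersections of orbits}
Pakovich \cite{Porb} has shown that two rational functions of degree at least two have a common iterate if they have orbits with infinite intersection. If orbits of two endomorphisms of $\PP^k$ have Zariski dense intersection, then each variety in Theorem~\ref{two} has a component with a dense set of points over one finitely generated field. Theorem~\ref{two} limits the splitting of these varieties. To go further one would need a substitute for Faltings' theorem, and we do not obtain the orbit theorem for $k>1$.


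\appendix
\section*{Appendix: A degree bound}

\begin{proof}[Proof of Lemma~A]
Since $\pi_1$ and $\pi_2$ are finite and $X$ is normal, there is a smooth open set $Y^\circ\subseteq Y$, with complement of codimension at least two, which maps into the smooth locus of $X\times X$. The map $\omega\mapsto(\omega,-\omega)$ identifies $M$ with the kernel of $\pi_1^*\Omega_X\oplus\pi_2^*\Omega_X\to\Omega_Y$ on $Y^\circ$. After removing a further set of codimension at least two, we may assume that this kernel is a subbundle. Its generic fiber is the conormal space of $Z$.

Let $C\subseteq Y^\circ$ be the smooth projective curve cut out by $k-1$ general members of $|a\,\pi_1^*A|$, where $a$ is large and divisible; if $k=1$ then $C=Y$. Put
\[
e=\pi_1^*A\cdot C=a^{k-1}\deg(\pi_1)A^k.
\]
By Flenner's theorem, applied to the Harder--Narasimhan quotients of $M$, the vector bundle $M|_C$ has maximal slope at most $-te$. The conormal bundle $N^\vee$ of $C$ in $Y$ is a sum of $k-1$ line bundles of degree $-ae$.

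Let $\mathcal L=\cO(A)\boxtimes\cO(A)$ on $X\times X$, so that $\mathcal L$ has degree at most $2e$ on $C$. Suppose a nonzero section of $\mathcal L^s$ has order $j$ at the generic point of $Z$. Then it has order at least $j$ at every point of $Z$ which is smooth on $X\times X$. So its terms of order $j$ define a regular section of $\Sym^j(\pi_1^*\Omega_X\oplus\pi_2^*\Omega_X)\otimes\mathcal L^s$ on $Y^\circ$. This section is nonzero, and it lies in the subbundle $\Sym^jM\otimes\mathcal L^s$ because it does so generically. If it has order $i$ along $C$, then its terms of order $i$ give a nonzero section on $C$ of
\[
E_{ij}=\Sym^jM\otimes\Sym^iN^\vee\otimes\mathcal L^s.
\]
Filtering first by $j$ and then by $i$, we conclude that
\[
h^0(X,sA)^2\le\sum_{i,j}h^0(C,E_{ij}).
\]

The maximal slope of $E_{ij}$ is at most $(2s-jt-ia)e$. So $E_{ij}$ has no nonzero sections unless $j\le2s/t$ and $i\le2s/a$, and the sum of the ranks in this range is at most $(2s/t+1)^k(2s/a+1)^{k-1}$. A section of $E_{ij}$ which vanishes at $2se+1$ points is zero, so $h^0(C,E_{ij})$ is at most $2se+1$ times the rank. Therefore
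\[
h^0(X,sA)^2\le(2s/t+1)^k\,(2s/a+1)^{k-1}\,(2se+1).
\]
Dividing by $s^{2k}$ and letting $s\to\infty$ gives $(A^k/k!)^2\le4^kt^{-k}\deg(\pi_1)A^k$, which is the required inequality.
\end{proof}

\begin{Remarkapp}
Bounding sections by filtering along a subvariety with positive normal bundle is an idea of Hartshorne \cite{Har}. It underlies the algebraicity theorems of Bost \cite{Bost} and of Bogomolov and McQuillan \cite{BM}. The case of the diagonal, which we used for Theorem~\ref{main}, is close to the degree bounds for Fano varieties obtained by Ran and Clemens \cite{RC} from positivity of the tangent sheaf.
\end{Remarkapp}


\begin{thebibliography}{99}

\bibitem{BM} F.~Bogomolov and M.~McQuillan, \emph{Rational curves on foliated varieties}, in: Foliation Theory in Algebraic Geometry, Springer, 2016, 21--51.

\bibitem{Bost} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001), 161--221.

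\bibitem{CP} F.~Campana and M.~P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019), 1--49.

\bibitem{DJ} M.~Dabija and M.~Jonsson, \emph{Endomorphisms of the plane preserving a pencil of curves}, arXiv:math/0703050.

\bibitem{DN} T.-C.~Dinh and V.-A.~Nguy\^en, \emph{Comparison of dynamical degrees for semi-conjugate meromorphic maps}, Comment. Math. Helv. \textbf{86} (2011), 817--840.

\bibitem{DS} T.-C.~Dinh and N.~Sibony, \emph{Sur les endomorphismes holomorphes permutables de $\PP^k$}, Math. Ann. \textbf{324} (2002), 33--70.

\bibitem{FP1} C.~Favre and J.~V.~Pereira, \emph{Foliations invariant by rational maps}, arXiv:0907.1367.

\bibitem{FP2} C.~Favre and J.~V.~Pereira, \emph{Webs invariant by rational maps on surfaces}, arXiv:1410.3133.

\bibitem{GTZ} D.~Ghioca, T.~J.~Tucker and M.~E.~Zieve, \emph{Linear relations between polynomial orbits}, Duke Math. J. \textbf{161} (2012), 1379--1410.

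\bibitem{Har} R.~Hartshorne, \emph{Cohomological dimension of algebraic varieties}, Ann. of Math. \textbf{88} (1968), 403--450.

\bibitem{HL} D.~Huybrechts and M.~Lehn, \emph{The Geometry of Moduli Spaces of Sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem{Jou} J.-P.~Jouanolou, \emph{Hypersurfaces solutions d'une \'equation de Pfaff analytique}, Math. Ann. \textbf{232} (1978), 239--245.

\bibitem{LPRT} F.~Lo~Bianco, J.~V.~Pereira, E.~Rousseau and F.~Touzet, \emph{Rational endomorphisms of codimension one holomorphic foliations}, arXiv:2007.12541.

\bibitem{Milnor} J.~Milnor, \emph{On Latt\`es maps}, in: Dynamics on the Riemann Sphere, Eur. Math. Soc., 2006, 9--43.

\bibitem{MYY} J.~Moraga, J.~I.~Y\'a\~nez and W.~Yeong, \emph{Polarized endomorphisms of log Calabi--Yau pairs}, arXiv:2406.18092.

\bibitem{Prec} F.~Pakovich, \emph{Recomposing rational functions}, Int. Math. Res. Not. (2019), 1921--1935.

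\bibitem{Ptame} F.~Pakovich, \emph{Tame rational functions: decompositions of iterates and orbit intersections}, J. Eur. Math. Soc. \textbf{25} (2023), 3953--3978.

\bibitem{Porb} F.~Pakovich, \emph{On intersections of orbits of rational functions}, arXiv:2612.39473.

\bibitem{RC} Z.~Ran and H.~Clemens, \emph{A new method in Fano geometry}, arXiv:math/0001120.

\bibitem{Ritt} J.~F.~Ritt, \emph{Prime and composite polynomials}, Trans. Amer. Math. Soc. \textbf{23} (1922), 51--66.

\bibitem{Rudin} W.~Rudin, \emph{Functional Analysis}, 2nd ed., McGraw-Hill, 1991.

\bibitem{Zhang} Y.~Zhang, \emph{A general endomorphism of\/ $\PP^k$ has trivial iterated centralizer}, arXiv:2609.09858.

\bibitem{ZM} M.~E.~Zieve and P.~M\"uller, \emph{On Ritt's polynomial decomposition theorems}, arXiv:0807.3578.

\end{thebibliography}

\end{document}
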